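# The six-vertex Peano curve at the free-fermion point and $\mathrm{SLE}_{8+4\sqrt3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kenyon, Miller, Sheffield and Wilson attached a space-filling curve to the six-vertex model and conjectured that its scaling limit is space-filling $\mathrm{SLE}_{\kappa'}$, with $\kappa'=8+4\sqrt3$ at the free-fermion point. We prove their conjecture at this point, in the full plane, with locally uniform convergence in the area parameterization.

We also show that the branches of the trees on either side of the curve converge, jointly with the height function, to the flow lines of the limiting Gaussian free field (GFF) with $\chi=\sqrt2$. These are $\mathrm{SLE}_\kappa$-type curves with $\kappa=8-4\sqrt3$. The proof uses no martingale observable for these discrete curves.

## 1 Introduction

Suppose that every edge of $\mathbf Z^2$ carries an arrow and that exactly two arrows point into each vertex. The six-vertex model with parameter $c>0$ gives such a configuration a factor $c$ for each vertex whose incoming arrows are opposite to each other. Its **height function** $\mathsf h$ is an integer-valued function on the faces, larger by $1$ on the right of each arrow than on its left. We work at the **free-fermion point** $c=\sqrt2$, under the full-plane measure obtained as the limit of large tori.

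Color the vertices even and odd. Turn each arrow by $45^\circ$ about its tail, to the left if the tail is even and to the right if it is odd, and let it end at the center of a face. Every vertex and every face center then meets two of the resulting segments. It was predicted in [KMSW17] that this curve converges to space-filling $\mathrm{SLE}_{\kappa'}$, with $\kappa'$ depending on $c$. For square ice ($c=1$) the prediction is $\kappa'=12$. Our main result confirms it for $c=\sqrt2$.

**Theorem 1.1.** *At the free-fermion point the segments almost surely form a single bi-infinite path. Orient it by a fair coin, rescale it by $\epsilon$, and let it spend time $\epsilon^2/2$ on each segment and visit $0$ at time $0$. As $\epsilon\to0$, it converges in law, locally uniformly, to whole-plane space-filling $\mathrm{SLE}_{8+4\sqrt3}$ from $\infty$ to $\infty$, parameterized by area.*

The curve separates two trees of discrete flow lines. We fix $\mathsf h$ modulo $2$ by the convention of Section 3.1, and modulo $4$ by a fair coin. For $j\in\mathbf Z/4\mathbf Z$, let $\mathcal T_j$ be the set of arrows whose direction is $i^{\mathsf h(f)+j}$ for one of the two adjacent faces $f$. Exactly one arrow of $\mathcal T_j$ leaves each vertex, and following these arrows gives the **branch** from that vertex. Let $H^\epsilon$ be $\frac{\pi}{\sqrt2}\mathsf h$ on the rescaled lattice.

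**Theorem 1.2.** *Let $\kappa=8-4\sqrt3$ and $\chi=\sqrt2$. Fix finitely many pairs $(z,j)$. Jointly with the convergence of $H^\epsilon$ to a whole-plane GFF $H$ modulo $2\pi\chi$, the branch of $\epsilon\mathcal T_j$ from the vertex nearest to $z$ converges to the flow line of $e^{i(H/\chi+j\pi/2)}$ from $z$. The convergence is locally uniform modulo parameterization. Each limit is a whole-plane $\mathrm{SLE}_\kappa(2-\kappa)$.*

The classical convergence theorems for lattice curves, such as [Smi01, LSW04, SS09], have SLE parameter in $[2,8]$ and rest on a discrete martingale. The value $12$ is known to arise for bipolar orientations of random planar maps, in the sense of contour functions [KMSW19]. For the present curve, the evidence in [KMSW17] is heuristic and numerical.

The closest earlier result is [BLR20]. The free-fermion model is a dimer model, and that paper identifies the limit of its Temperley spanning tree with the flow lines of its limiting height function, for $\chi=1/\sqrt2$. Theorem 1.2 finds a second imaginary geometry in the same configuration, with $\chi$ doubled. No analog of Wilson's algorithm is known for the trees $\mathcal T_j$.

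Our method is to confine the discrete branches to a light cone of the limiting field and then to shrink its opening angle to zero. Suppose that continuum flow lines of relative angle $a>0$ are barriers for the branches. A reflection shows that a branch cannot always follow such a barrier. A gain at many scales then makes the lines of angle $a-\delta$ barriers as well. The gain $\delta$ does not decay for large $a$, which also supplies the first barrier.

The use of flow lines of dual angles as barriers follows the study of light cones in [Mil18]. Improving an optimal constant by events at many scales is the scheme of [GM21], and is related to the enhancement argument of [AG91]. The compactness argument in Section 4.4 is in the spirit of [AL87].

**Remark 1.3.** Exact solvability enters only through Proposition 3.2 and Lemma 3.3. We do not prove their analogs for other values of $c$, and we do not treat bounded domains.

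Throughout, $\kappa=8-4\sqrt3$ and
$$\chi=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2=\sqrt2,\qquad \lambda=\frac\pi{\sqrt\kappa},\qquad \lambda'=\lambda-\frac\pi2\chi,\qquad \theta_c=\frac{\pi\kappa}{4-\kappa}\in\Big(\frac\pi{10},\frac\pi2\Big).$$

### Outline

Section 2 collects facts about the GFF and its flow lines, and Section 3 treats the discrete model. Section 4 proves the barrier estimate. Section 5 deduces Theorem 1.2, shows that branches coalesce, and proves Theorem 1.1.

## 2 Preliminaries

### 2.1 Lifts and crossings

For a simple arc $\sigma$, a **lift** is a continuous real-valued version of $\arg(\sigma(t)-\sigma(s))$, $s<t$. For a piecewise smooth arc this amounts to a real-valued version of the tangent direction. Lifts pass to subarcs, and to conformal images once a branch of the argument of the derivative is fixed. An arc from $\mathbf R$ into the upper half-plane $\mathbf H$ has the **standard lift** if its initial direction is in $[0,\pi]$. We compare lifts by Hopf's theorem: the total turning of a crosscut of a smooth Jordan domain is determined by its endpoints and its directions there.

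A sequence of arcs $\sigma_n$ **crosses** an arc $\gamma$ from right to left if there is a closed topological rectangle such that

- a subarc of $\gamma$ traverses it lengthwise without touching its long sides;
- for infinitely many $n$, a subarc of $\sigma_n$ traverses it from the right side to the left side.

For lifted arcs the crossing is **compatible** if, after an isotopy to perpendicular segments, the lift of $\sigma_n$ exceeds that of $\gamma$ by $\pi/2$. For crossings from left to right we require $-\pi/2$.

### 2.2 Imaginary geometry review

The GFF has covariance asymptotic to $-\log|z-w|$. A **$\theta$-line** of a field $h$ is a flow line of $e^{i(h/\chi+\theta)}$. The boundary values on its left and right sides are $\chi(\text{direction}-\theta)\mp\lambda'$, so it has angle $\theta-\pi/2$ in the convention of [MS16, MS17]. These values select a lift. Raising the lift and the angle by $2\pi$ gives the same curve. Coordinates change by $h\mapsto h\circ\psi-\chi\arg\psi'$.

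Angles refer to a real-valued representative of $H$. Its choice is immaterial, since adding $2\pi\chi$ lowers all angles by $2\pi$. We use the following facts from [MS16, MS17] and [DMS21, Section 1.4].

- Flow lines are locally determined by the field. Those of $H$ are simple and transient.
- Lines with equal angles merge when they meet. Lines whose angles differ by $\pi$ do not meet. Lines whose angles differ by $\pi/2$ cross at most once and do not otherwise touch.
- The $0$-lines and $\pi$-lines from two points enclose a Jordan domain, whose boundary has zero area. It is the region filled by space-filling $\mathrm{SLE}_{16/\kappa}$ between its visits to these points.
- That curve is continuous. Thus the lines from a fine grid cut any bounded set into small **cells**. Also, any subarc of a flow line lies, apart from an arbitrarily short initial piece, on a line with the same angle from a nearby rational point.

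A flow line **follows** a smooth lifted arc if, suitably stopped, it is within a prescribed small distance of the arc modulo parameterization and has the same lift.

**Lemma 2.1.** *Consider finitely many smooth simple lifted arcs, each with an angle. Each starts in the interior, or with the standard lift at a boundary point from which a line with its angle exists. Suppose that two arcs meet only*

1. *by merging, with equal angles and lifts, or*
2. *at a transversal crossing where the difference of the angles and the difference of the lifted directions lie in the same component of $\mathbf R\setminus\pi\mathbf Z$.*

*Then with positive probability the flow lines follow the arcs. This remains true conditionally on some of the lines and on the field in a closed Jordan domain, if the other arcs enter that domain only after merging into those lines.*

*Proof.* Reveal the lines in turn. A line has positive conditional probability of following any arc in the unexplored region, and of hitting an earlier line at its end if the height difference allows it; see [MS17, Lemmas 3.8 and 3.9] and [MW17, Lemmas 2.3 and 2.5]. Conditions 1 and 2 are the height differences for merging and crossing [MS17, Theorem 1.7]. At an interior starting point, any lift is obtained by adding a smooth function equal to a multiple of $2\pi\chi$ nearby. ∎

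### 2.3 Estimates for the GFF

We call a family of laws **uniformly equivalent** if an event of small probability under one has uniformly small probability under the others. By the Cameron–Martin theorem, this holds for restrictions of GFFs to a set near which their domains and boundary data agree, provided the difference of their means is bounded on a fixed neighborhood. The same theorem gives, for any event $F$ and $\phi\in C_0^\infty$,
$$\mathbf 1_F(h+\delta\phi)\to\mathbf 1_F(h)\quad\text{in probability as }\delta\to0.\tag{2.1}$$

**Lemma 2.2.** (i) *Let $h$ be a GFF on an open subset of $\mathbf H$. Let $f_i\ge0$ depend on $h$ in half-annuli about $0$ which are separated by factors of at least $10$. Then $\mathbf E\prod f_i\le\prod(\mathbf Ef_i^4)^{1/4}$.*

(ii) *For each $p_1>0$ there is $p>0$ with the following property. If $f_1,\dots,f_m\in[0,1]$ depend on $H$ modulo $2\pi\chi$ in disks $B_i$ whose doubles are disjoint, and $\mathbf Ef_i\le p$, then $\mathbf E\prod f_i\le p_1^m$.*

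*Proof.* Suppose the covariance of jointly Gaussian vectors $X_i$ is at most $k$ times its block diagonal part. Then $\mathbf E\prod f_i(X_i)\le\prod(\mathbf Ef_i(X_i)^k)^{1/k}$ by [CDP15, Theorem 1]. This extends to fields by martingale convergence.

For (i), take cutoffs $\zeta_i$ with disjoint supports, equal to $1$ on the half-annuli, with $|\nabla\zeta_i|\le1/|z|$. Hardy's inequality $\int v^2/|z|^2\le\int|\nabla v|^2$ gives $\sum\|\zeta_iv\|_\nabla^2\le4\|v\|_\nabla^2$. By duality the hypothesis holds with $k=4$.

In (ii), the Poincaré inequality gives the hypothesis in the same way for $H$ modulo constants on the disks $\frac74B_i$, with a universal $k$. Let $O_i$ be the event that the harmonic extension of $H$ into $\frac32B_i$ oscillates by more than $M$ on $\frac54B_i$. Given the field outside the disks $\frac32B_i$, the $f_i$ are independent. Off $O_i$, uniform equivalence bounds the conditional mean of $f_i$ by some $p'$ which tends to $0$ with $p$, for fixed $M$. Hence $\mathbf E\prod f_i\le(p'+\mathbf P[O_1]^{1/k})^m$. Take $M$ large and then $p$ small. ∎

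A **pattern** is a closed square $D$ with one or two disjoint smooth lifted arcs $\beta_j$, each with an angle, which pass through $D$ and start and end outside it. Fix a disk $\Omega$ containing the pattern, and a GFF $h_\Omega$ on $\Omega$.

We normalize a conformal map $\psi$ on $\mathbf H$ by a rational translation and dilation, so that $\psi(B(i,\frac12))\supset\Omega$ and $\psi(i)$, $\psi'(i)$ are bounded. We take $\arg\psi'(i)\in[0,2\pi)$. By Koebe's theorem, normalized maps form a precompact family. Write $h^\psi$ for the image of a field $h$ under $\psi$.

**Lemma 2.3.** *Let $h$ be a GFF on $\mathbf H$ with piecewise constant boundary data. Suppose that for each normalized $\psi$ the arcs $\psi^{-1}(\beta_j)$ extend, outside $\psi^{-1}(D)$, to disjoint arcs $\xi_j$ from the boundary as in Lemma 2.1. Up to small perturbations, the $\xi_j$ can be taken from a finite list. Moreover, for each $c>0$ there is $q>0$ such that the following holds for every $\psi$ and every set $\mathcal G$ of fields on $D$.*

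*If with probability at least $c$ we have $h_\Omega|_D\in\mathcal G$ and the lines of $h_\Omega$ follow the $\beta_j$, then with probability at least $q$ we have $h^\psi|_D\in\mathcal G$ and the lines of $h$ follow the $\xi_j$.*

*Proof.* By compactness it suffices to treat $\psi$ near a given $\psi_0$, with the same arcs $\xi_j$. Let $F$ be the event that they are followed, and let $D^+$ be a small neighborhood of $\psi_0^{-1}(D)$. Let $F_0$ be the event that lines from some rational points outside $D^+$ follow the arcs $\psi_0^{-1}(\beta_j)$, with a tolerance between those for $\beta_j$ and $\xi_j$.

By uniform equivalence, $\mathbf P[F_0,\ h^\psi|_D\in\mathcal G]$ is bounded below. By Lemma 2.1 the boundary lines can be made to merge into the lines in $F_0$. So $\mathbf P[F\mid h|_{D^+}]>0$ almost surely on $F_0$. This random variable depends on neither $\psi$ nor $\mathcal G$, and the claim follows. ∎

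**Lemma 2.4.** *Fix finitely many patterns with the same square and one arc of angle $0$. Suppose that to each rational translate and dilate $D'$ of the square we attach one of the arcs and an event determined by $H|_{D'}$ modulo $2\pi\chi$. Suppose that with probability at least $c>0$ the event occurs and the arc is followed. Then almost surely, in every time interval, every $0$-line from a rational point follows the arc through infinitely many disjoint, arbitrarily small squares whose events occur.*

*Proof.* Condition on the line up to a rational capacity time. Let $\psi$ map $\mathbf H$ into its complement, taking a neighborhood of $0$ in $\mathbf R$ to the two sides of the tip. Near $0$ the field is absolutely continuous with respect to the scale invariant GFF coupled with chordal $\mathrm{SLE}_\kappa$. Apply Lemma 2.3 to the maps $\psi(100^{-k}\,\cdot)$. Each $k$ succeeds with probability at least $q$, so infinitely many succeed with probability at least $q$. This event belongs to the germ $\sigma$-algebra at $0$, which is trivial. ∎

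### 2.4 Traps

Consider two $\theta$-lines which merge and a $(\theta+\pi/2)$-line which crosses both before they merge, all from rational points. The closed triangle they bound is a **$\theta$-trap**. It lies between the $\theta$-lines and to the right of the third line. The common continuation of the $\theta$-lines is its **trunk**, which never returns to the trap.

**Lemma 2.5.** *Almost surely:*

(i) *For each fixed $\theta$, every rational point is inside arbitrarily small $\theta$-traps. Its $\theta$-line passes through the interiors of arbitrarily small $\theta$-traps in every time interval. It leaves these traps along their trunks.*

(ii) *For each bounded set and $s>0$, there are finitely many $0$-traps and $\pi$-traps of diameter less than $s$, and compact subsets of their interiors called **cores**, with the following property. Any sequence of arcs of diameter at least $s$ in the set crosses a $0$-line or a $\pi$-line, or meets a core infinitely often.*

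*Proof.* A trap of prescribed shape has positive probability by Lemma 2.1. So (i) follows from scale invariance and germ triviality at the starting point, and from Lemma 2.4.

For (ii), take the $0$-lines and $\pi$-lines from a grid so fine that the cells near the set have diameter less than $s/10$. They form a finite plane graph. Put a small trap around each grid point and one on each edge. Choose the cores so that removing them breaks the graph into arcs and tripods. Any two sectors around such a piece are separated by a flow line. So arcs which avoid the cores and make no crossing stay within $o(1)$ of one closed cell together with the pieces attached to it. This set is simply connected and has diameter less than $s$. ∎

## 3 The discrete model

### 3.1 Branches

For an arrow $e$, let $\frac\pi2d(e)$ be its direction and $\bar{\mathsf h}(e)$ the mean of its two adjacent heights. Put $\omega(e)=d(e)-\bar{\mathsf h}(e)$, with $d$ lifted along directed paths.

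An arrow has two continuations. *The left one raises $\omega$ by $1$ and the right one lowers it by $1$.* Indeed, the left continuation either turns left and keeps $\bar{\mathsf h}$, or goes straight and lowers $\bar{\mathsf h}$ by $1$. The other case is symmetric. We fix the parity of $\mathsf h$ so that $\omega\equiv-\frac12$ modulo $2$ on arrows with an odd head.

Now $\mathcal T_j=\{e:\omega(e)\equiv j\pm\frac12\bmod4\}$ contains exactly one arrow out of each vertex. Along a branch, $\omega$ alternates between two values. A branch cannot close up, because a cycle would change $\omega$ by $\pm4$.

A **strand** is a finite piece of a branch, traversed forward or backward, with a lift. We call the sense of traversal its **type**. Its **angle** is the number $\theta\in\frac\pi2\mathbf Z$ for which its lifted direction is always $\frac\pi2\bar{\mathsf h}+\theta\pm\frac\pi4$. Reversing a strand adds $\pi$ or $-\pi$ to both its lift and its angle.

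**Lemma 3.1.** (i) *The segments in Theorem 1.1 form the interface between the midpoints of the edges of $\mathcal T_0$ and those of $\mathcal T_2$.*

(ii) *Let a horizontal and a vertical rectangle form a cross. Suppose a strand of angle $\theta_1$ traverses the first eastward with lift $0$, and a strand of the same type and angle $\theta_2$ traverses the second southward with lift $-\pi/2$. Then $\theta_1>\theta_2$.*

*Proof.* The two segments at a vertex split its four edges into two groups. Each group consists of an outgoing arrow and the arrows of which it is the left continuation, at an odd vertex, or the right continuation, at an even vertex. By the parity convention one group is in $\mathcal T_0$ and the other in $\mathcal T_2$. This gives (i).

For (ii), reversing both strands reduces to the forward type. At its last vertex on the second strand, the first strand leaves on the left side. By Hopf's theorem its lift there is the one obtained by continuing from the second strand. Write $\theta_2=j\pi/2$. The second strand takes its right continuation, so it arrives with $\omega=j+\frac12$. The first therefore leaves with $\omega=j+\frac32$, and $\theta_1\ge(j+1)\pi/2$. ∎

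### 3.2 Locality

Take the uniform dimer model on the medial lattice, whose vertices are the edges of $\mathbf Z^2$. Each dimer pairs a horizontal and a vertical edge at a common vertex. Orient the horizontal edge toward this vertex and the vertical edge away from it. This gives the free-fermion model [EKLP92]. The torus measures converge [KOS06], so the law of the arrows has all the symmetries of $\mathbf Z^2$. Temperley's bijection encodes the dimers by a uniform spanning tree and its dual, both oriented toward $\infty$.

**Proposition 3.2** ([Ken01, LSW04, BLR20]). *The field $H^\epsilon$ converges to $H$, jointly with the branches of the two Temperley trees. The limiting branches are flow lines with parameter $1/\sqrt2$ in place of $\chi$. In particular they are locally determined by $H$.*

The cited results are for wired domains. The full-plane statement follows because the wired model in a large square agrees with the full-plane model on a given bounded set with probability close to $1$, uniformly in $\epsilon$. From now on $\epsilon_n\to0$ and $H_n=H^{\epsilon_n}$.

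**Lemma 3.3.** *Let $K_1,\dots,K_m$ be disjoint closed squares or disks, and let $A_n^i$ be events determined by $H_n|_{K_i}$. Suppose that $(H_n,\mathbf 1_{A^1_n},\dots,\mathbf 1_{A_n^m})$ converges in law to $(H,\mathbf 1_{A^1},\dots,\mathbf 1_{A^m})$. Then the $A^i$ are conditionally independent given $H$, and $\mathbf P[A^i\mid H]$ is determined by $H$ on any neighborhood of $K_i$.*

*Proof.* Choose small neighborhoods $K_1\Subset U_0\Subset U_1\Subset U_2$ away from the other sets. Let $G_n$ be a fixed function of the other indicators, times a bounded continuous function of $H_n$ on a bounded set. Let $G$ be its limit. It suffices to find, for any finitely many such $G$, a function $f\in[0,1]$ of $H$ near $U_2$ for which $\mathbf E[(\mathbf 1_{A^1}-f)G]$ is arbitrarily small. Weak compactness and induction on $m$ then give the lemma. For this purpose we may work in a large wired square.

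For finite $Z\subset U_1$, let $\tau_n$ be the union of the primal Temperley branches from $Z$, each stopped on leaving $U_2$. It converges to a finite union $\tau$ of disjoint trees, each with one tip, and $\tau$ is determined by $H$ near $U_2$.

*Step 1: reduction to $\tau_n$.* The primal tree in $U_0$ determines the dual tree there except for its orientation. The orientation of a dual edge in $K_1$ is ambiguous only if the edge lies on a dual path with both ends on $\partial U_0$. Near $K_1$ these paths converge to finitely many arcs of the limiting dual tree, whose orientations are determined by $H|_{U_1}$. The additive constant in $H_n$ is read from a smooth average. So, up to an arbitrarily small $L^1$ error,
$$\mathbf 1_{A_n^1}=\sum\nolimits_l\phi_l(H_n)F_{l,n}.$$
Here the $\phi_l$ form a finite continuous partition of unity depending on the field in $U_1$, and $F_{l,n}\in[0,1]$ depends on the primal tree in $U_0$.

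Now take $Z$ dense enough. By Schramm's finiteness theorem [Sch00, Theorem 11.1], with probability close to $1$ the continuations of $\tau_n$ from its tips add nothing near $U_0$, and Wilson's algorithm completes the tree in $U_0$ with walks of small diameter. These walks do not reach the other $K_i$, and by Proposition 3.2 they change $G_n$ little. We may thus replace $F_{l,n}$ by its conditional mean given $\tau_n$.

*Step 2: the rest of the tree sees only $\tau$.* Let $\tau_n,\tau_n'$ be two sequences of possible values with the same typical limit $\tau$. We claim that the conditioned trees can be coupled so that, with probability tending to $1$, the branches from any given finite set are uniformly close and agree outside any given neighborhood of $\tau$.

The continuations are generated by running Wilson's algorithm from the tips $x_1,\dots,x_k$ in turn, with $\tau_n$ added to the root, and conditioning on creating no cycle. In particular the walk from $x_i$ must end off its own component. Divide its law by the probability that it reaches a fixed small distance before returning to that component. These factors cancel in the conditioning, and the normalized mass of the acyclic outcomes stays away from $0$ and $\infty$. So we may compare the normalized laws one path at a time.

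First change only the component of $x_i$. The reversed walk is a simple random walk weighted by the Poisson kernel at $x_i$, and the two normalized kernels have the same limit ([LSW04, Proposition 2.2], [CS11]). The reversed walks can thus be coupled to agree until they are close to $x_i$, after which they stay close to it. Erasing loops from the reversed walk gives the correct law [Law91], and the resulting paths agree until they approach $x_i$.

Next change the rest of the root. Now the forward walks can be coupled until they approach a place where the roots differ. By the Beurling estimate both then stop nearby, and their forward loop-erasures agree until they approach that place. In both comparisons the remaining pieces are small, since loop-erased walk has no macroscopic quasi-loops [Sch00]. The second comparison also handles all later branches. This proves the claim.

The coupled trees have the same limiting field. By Step 1 applied to the other $K_i$, they also give the same indicators with high probability. So $\mathbf E[G_n\mid\tau_n]$ is asymptotically a function of $\tau$. We can take $f=\sum_l\phi_l(H)\mathbf E[F_l\mid\tau]$, where $F_l$ is a subsequential limit of $F_{l,n}$. ∎

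In particular, Lemma 2.2(ii) applies to limits of discrete events, after a slight enlargement of the disks.

## 4 Barrier estimate

In this section we show that strands cannot escape to the left of a flow line with a larger angle. We pass to a subsequence and use a Skorokhod representation. Thus $H_n\to H$ almost surely, and the indicators of the countably many local events used below converge almost surely. We also fix shifts $m_n\in2\pi\mathbf N_0$, with either $m_n=0$ or $m_n\to\infty$. The second case serves only for a proof by contradiction.

### 4.1 Definition of events

Let $\gamma$ be a flow line. Let $\psi$ map $\mathbf H$ conformally onto a Jordan domain on its left, taking $[-2,2]$ with direction $0$ to a lifted subarc of $\gamma$. For $t>0$ and compact $K\subset\mathbf H$, a **$(t,K)$-arm** is a simple arc from $[-1,1]$ into $\mathbf H$ with the standard lift, consisting of

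- an initial piece of diameter at most $t$, followed by
- the preimage of a strand, contained in $K$ and carrying the inherited lift.

We say that $\gamma$ **emits at angle $\theta$** if the following holds for some $\psi$ and $s>0$. For every $t$ there is $K$ such that, for infinitely many $n$, some $(t,K)$-arm has diameter at least $s$ and a strand of angle at most $\theta-m_n$. Countably many maps $\psi$ suffice here.

A compatible right-to-left crossing by such strands implies emission. Indeed, take the last passage at height $t$ in the coordinate $\ps i$ and extend it vertically downward.

**Property $\mathsf P(a)$.** For each $\theta\in\frac\pi2\mathbf Z$ and $\theta'\ge\theta+a$, almost surely no $\theta'$-line from a rational point emits at angle $\theta$.

By Section 2.2, this also covers lines started on other flow lines, away from their starting points.

**Proposition 4.1.** *With $m_n=0$, property $\mathsf P(a)$ holds for every $a>0$.*

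### 4.2 Initial bound

Call an arc **taut** if its endpoints realize its diameter. For a strand or a subarc of a flow line, let $w$ be the lifted direction of its chord minus its angle. This does not depend on the choice of lift. Let $\bar H_n(B)$ and $\bar H(B)$ be fixed smooth averages of the fields over a disk $B$.

Let $N_n(B)$ be the maximum of $w-\bar H_n(B)/\chi$ over taut strands in $B$ whose diameter is at least a tenth of its radius.

**Lemma 4.2.** *There is $p>0$ such that the following holds. If $\limsup_n\mathbf P[N_n(B)>m_n+C_0]\le p$ for some $C_0$ and all disks of radius at most $1$, then $\mathsf P(a)$ holds for large $a$.*

*Proof.* Define $N(B)$ as the supremum of $|w-\bar H(B)/\chi|$ over the corresponding subarcs of $\theta'$-lines. It is locally determined, and its law does not depend on $\theta'$. It is finite, since apart from short initial pieces these subarcs lie on finitely many lines.

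Call $B$ bad if $N_n(B)>m_n+C_0$ for large $n$, or $N(B)>C_1$, or $\bar H(B)$ differs by more than $C_1$ from the average over a neighboring disk of a fixed grid. For large $C_1$ this has probability at most $2p$.

Consider an arm of diameter at least $s$ with a tiny initial piece, from a $\theta'$-line $\gamma$. Take a small circle about its starting point. At their first hitting times of the circle, the arm and the future of $\gamma$ have lifts within $4\pi$ of each other, by Hopf's theorem. Just before these times, each has a taut subarc of comparable size with the same lift up to a universal constant. The values of $w$ for these two subarcs differ by at least $m_n+a-O(1)$. So, if $a$ is large, one of a bounded number of disks covering the circle is bad.

This happens on $k$ consecutive circles whose radii have ratio $100$. There are at most $C^k$ choices for their approximate center and for the bad disks. By Lemmas 2.2(ii) and 3.3 the probability is at most $(Cp_1)^k$. This tends to $0$ if $p$ is small. ∎

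### 4.3 Improving the barrier

**Proposition 4.3.** *For each $a_0>0$ there is $\delta>0$ such that $\mathsf P(a)$ implies $\mathsf P(a-\delta)$. This holds for all $a\ge a_0$ if $m_n=0$, and for all real $a$ if $m_n\to\infty$.*

Assume $\mathsf P(a)$, and let $\delta<\pi/10$ be small. Fix $\theta$, a type of strand, and a $\theta'$-line $\gamma$ with $\theta'\ge\theta+a-\delta$. Increasing $a$, we may assume equality. Condition on $\gamma$ up to a finite time, and fix $\psi$ and $s<1/10$. We stop arms when their diameter reaches $s$.

Add $\chi(\theta+a)$ to the field, so that $0$-lines are barriers. Angles of strands still refer to the original field. In the coordinate $\psi$, the field near $[-1,1]$ is absolutely continuous with respect to the GFF $h$ on $\mathbf H$ with boundary value $\delta\chi-\lambda'$. We will bound the conditional probability of emission given $H$ by functions of the field near $[-1,1]$. It suffices to show that these tend to $0$ in $L^1$ under the law of $h$.

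Cover $[-1,1]$ by $O(1/r)$ intervals of length $r$, and translate one of them to $[r,2r]$. Let $\eta$ be the $0$-line from $0$, stopped on leaving $B(0,\frac12)$. It is an $\mathrm{SLE}_\kappa(-u;u-2)$ with $u=\delta\chi/\lambda$, so it touches $\mathbf R_+$ but not $\mathbf R_-$. Let $\mathbf K$ be the closed union of the components on its right whose boundaries meet $[0,3r]$.

#### Confinement

**Lemma 4.4.** *Almost surely, for each neighborhood of $\mathbf K$ there is $t$ such that, for every $K$ and all large $n$, all $(t,K)$-arms from $[r,2r]$ with angle at most $\theta-m_n$ stay in that neighborhood.*

*Proof.* Let $\Phi$ map the component on the left of $\eta$ onto $\mathbf H$, sending a point of the circular boundary to $\infty$. Consider the excursions of an arm above the curve $\operatorname{Im}\Phi=t'$. Suppose an excursion is not enclosed by an earlier one. Then its starting point can be joined to $\Phi^{-1}(\infty)$ without meeting the earlier part of the arm. By Hopf's theorem, its downward extension has the standard lift in the coordinate $\Phi$.

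Apply $\mathsf P(a)$ to $\eta$ in this coordinate. If the excursion containing the end of the initial piece is not enclosed, it is an arm with a small initial piece. So its diameter is small once $t$ and $t'$ are, whatever $K$ is. Later excursions which are not enclosed are arms with initial pieces of diameter $t'$. For fixed $t$ and $K$, their diameters tend to $0$ as $n\to\infty$ and then $t'\to0$. Every other excursion lies in the initial piece or is enclosed by one of these.

So, outside a small neighborhood of its starting point, the arm stays in $K$ and within $o(1)$ of the closed components on the right of $\eta$. Only finitely many of these meet $K$, and they are disjoint in $K$. The arm therefore stays near those which come close to its starting point. For small $t$ these lie in $\mathbf K$. ∎

#### The survival exponent

Let $g_t$ and $W$ be the Loewner maps and driving function of $\eta$, and let $V^L,V^R$ be its force points. Say that $\eta$ is **alive** until it swallows $3r$. Put
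$$X=g_t(3r)-W,\qquad Y=W-V^L,\qquad J=\frac X{X+Y},$$
with $J=0$ after death. We use the clock $k=\log\frac{X+Y}{3r}$, with filtration $\mathcal F_k$. The hull has diameter $O(re^k)$ at time $k$. We have $dk=2\,dt/(XY)$, and $V^R-W\le X$ gives
$$dJ\le\Big(\frac u2-J\Big)dk+\sqrt{\kappa J(1-J)/2}\;dB.\tag{4.1}$$

Let $\beta=1-2u/\kappa$ and $\nu=\beta(1-u/2)$. By Itô's formula, $J^\beta e^{\nu k}$ is a supermartingale; compare [SW05]. Let $\mathbf Q$ be the law of $\eta$ weighted by it, with the lost mass sent to a cemetery state.

**Lemma 4.5.** *Uniformly for small $u$, at stopping times $k$ and for $y\in(0,1)$,*
$$\mathbf P[\text{alive at }k+\tfrac12\mid\mathcal F_k]\le CJ_k^\beta,\tag{4.2}$$
$$\mathbf Q\big[J\wedge(1-J)\le y\text{ somewhere in }[k+1,k+2]\mid\mathcal F_k\big]\le Cy^c.\tag{4.3}$$
*If $J_k\in[\frac13,\frac23]$, then (4.3) also holds for $[k,k+1]$.*

*Proof.* The probability of reaching $\frac12$ is at most $(2J_k)^\beta$. Until then, after a time change of bounded speed, $8J/\kappa$ is dominated by a squared Bessel process of dimension $2-2\beta$. Started at $x$, that process survives a fixed time with probability $O(x^\beta)$. This gives (4.2).

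If $J$ falls to $y$ after time $k+1$, the weight relative to time $k$ is at most $C(y/J_k)^\beta$. Together with (4.2), this bounds that part of (4.3).

For the other part let $Z=(1-J)^{-c}$. For small $c$, (4.1) shows that $Z$ has drift at most $C-c'Z^{1+1/c}$. Its mean is therefore bounded after time $\frac12$, whatever its starting value, and $Z-Ck$ is a supermartingale. The maximal inequality and (4.2) finish the proof. The last assertion follows from the same two supermartingales. ∎

So $\eta$ reaches a macroscopic size alive with probability $O(r^\nu)$, where $\nu\uparrow1$ as $\delta\to0$. We need an additional power of $r$ which does not depend on $\delta$.

#### Blocking at one scale

Consider the pattern with $D=[-1,1]^2$ and two horizontal arcs:

- $\beta_1$ at height $\frac18$, with lift $0$ and angle $0$;
- $\beta_2$ at height $-\frac18$, with lift $\pi$ and angle $11\pi/10$.

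Let $S$ be the limit of the events that a strand of our type, with angle at most $\theta-m_n$, traverses $[-\frac12,\frac12]\times[-\frac14,\frac14]$ eastward with lift $0$. By Lemma 3.3, the event $\mathcal G=\{\mathbf P[S\mid H]\le\frac12\}$ is determined by the field in $D$. We make the same definitions in every rational translate and dilate of $D$.

**Lemma 4.6.** *The hypothesis on $\mathcal G$ in Lemma 2.3 holds, with $c$ depending only on $a_0$.*

*Proof.* Let $Rz=-i\bar z$ and $\iota h=-h\circ R+\chi(\alpha-\pi/2)$. The map $R$ takes $\phi$-lines of $h$ to $(-\phi-\alpha)$-lines of $\iota h$. Choose
$$\alpha\in(2a+\tfrac\pi2\mathbf Z)\cap[2a_0\wedge\tfrac\pi4,\tfrac{3\pi}4],\qquad\text{with }\alpha\le2a\text{ if }m_n=0.$$
Then $\iota$ is a limit of exact symmetries of the model. These consist of a diagonal reflection, an integer shift of $\mathsf h$, and, if needed for parity, a unit translation.

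The mirror image of a strand realizing $S$ goes southward and has angle at least $\theta+2a-\alpha+m_n$. For large $n$ this is at least $\theta-m_n$. By Lemma 3.1(ii), the discrete event and its mirror image are disjoint. Hence $\mathbf P[S\mid H=h]+\mathbf P[S\mid H=\iota h]\le1$, and $\mathcal G\cup\iota\mathcal G$ has full measure.

Take $h_\Omega$ with constant mean $\chi(\alpha-\pi/2)/2$, so that its law is invariant under $\iota$. At the four crossings of $\beta_1,\beta_2$ with their mirror images, the differences of angles and of lifted directions are
$$(\alpha,\tfrac\pi2),\qquad(\alpha+\tfrac{11\pi}{10},\tfrac{3\pi}2)\ \text{twice},\qquad(\alpha+\tfrac{11\pi}5,\tfrac{5\pi}2).$$
By Lemma 2.1, all four arcs are followed with positive probability. By (2.1) and compactness, this probability is bounded below in $\alpha$. The event is invariant under $\iota$, so $\mathcal G$ occurs on at least half of it. ∎

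Fix a small $b>0$. A **trial** takes place at a time $k\ge L$ when $J_k\in[b,1-b]$, where $L$ will be large. We use the coordinate $(g-W)/X$, with $g$ the Loewner map at that time. Let $h_*$ be the GFF with boundary values $2\lambda-\lambda'$ on $[0,1]$ and $-\lambda'$ elsewhere. The conditional field is $h_*$ plus a bounded harmonic function, whose boundary values are $0$ on $[-b,\frac12]$ and $\delta\chi$ on $(1,\infty)$.

Apply Lemma 2.3 to $h_*$ and to the map from this coordinate to the original plane. Take $\xi_1$ from $0$ and $\xi_2$ from $2$. The line of angle $11\pi/10$ from $2$ exists because $\theta_c>\pi/10$. We keep the square and $\xi_2$ in $B(0,5)$, and let $\xi_1$ end with a vertical segment up to a large height $\varrho\gg1/b$. Thus $\xi_2$ runs backward along the right side of $\xi_1$ through the square.

The trial **succeeds** if $\eta$ follows $\xi_1$, the line $\tilde\eta$ of angle $11\pi/10-\delta$ from $2$ follows $\xi_2$, and $\mathcal G$ occurs. We claim that, for all small $\delta$,
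$$\mathbf P[\text{success}\mid\mathcal F_k]\ge2q,\qquad q=q(a_0,b,\varrho)>0.\tag{4.4}$$

To see this, let $\phi_0$ be a smooth cutoff near $2$. After subtracting $\delta\chi\phi_0$, the field near the arcs and the square is uniformly equivalent to $h_*$. Let $\phi_1\in C_0^\infty(\mathbf H)$ equal $0$ near $\xi_1$ and $\phi_0-1$ near $\xi_2$. Then $\eta$ and $\tilde\eta$ are the lines of angles $0$ and $11\pi/10$ of the modified field plus $\delta\chi\phi_1$. So (4.4) follows from Lemmas 2.3 and 4.6, with (2.1) applied to the finitely many events that the arcs are followed.

**Lemma 4.7.** *Suppose that a trial succeeds, with $re^k\ll bs$, and that $S$ fails in its square. Then for small $t$, every $K$ and large $n$, no $(t,K)$-arm from $[r,2r]$ with angle at most $\theta-m_n$ has diameter $s$.*

*Proof.* Stop such an arm when it first hits the semicircle of radius $10/b$ in the trial coordinate. Take thin tubes around $\xi_1$ and $\xi_2$. Let $G$ be the Jordan domain bounded by the left sides of the two tubes, a segment across the western part of the square, the real line and the semicircle.

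By Lemma 4.4, the arm cannot pass to the left of the first tube. So it starts outside $G$ and ends in $\overline G$. Consider its last entrance into $G$. By Hopf's theorem, its lift there is determined by the standard lift at its start.

If it enters through the segment, it passes along the corridor formed by the tubes. It then realizes the event defining $S$, which is impossible for large $n$.

Otherwise it enters through the side of the second tube. Its reversal then crosses $\tilde\eta$ compatibly from right to left, with angle at most $\theta+\pi-m_n$. For the original field, $\tilde\eta$ has angle greater than $\theta+\pi+a$. This contradicts $\mathsf P(a)$. ∎

#### Blocking at many scales

Make trials at those times $k_i=iL+1$, $1\le i<\ell$, at which $J\in[b,1-b]$. Let $Z_\ell$ be the number of successes.

**Lemma 4.8.** *The constants $b,\varrho,L$ and $c>0$ can be chosen independently of small $\delta$ so that*
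$$\mathbf E\big[2^{-Z_\ell};\ \text{alive at }\ell L+1\big]\le Ce^{-(\nu L+c)\ell}.$$

*Proof.* Call a trial **promising** if $\eta$ follows $\xi_1$ and, given $\eta$ up to the end of that arc, success has probability at least $q$. By (4.4) this has conditional probability at least $q$.

At the end of such a trial, the Loewner images of the square and the second tube lie in two half-disks of radius $C(b)X_{k_i}$, centered at $V^L$ and $g(3r)$. Call the trial **spoiled** if $\eta$ later enters the doubled half-disks. At the first such time, one side of $\eta$ is accessible from $\infty$ only through a half-disk. So $X\wedge Y\le C(b)X_{k_i}$, and hence
$$J\wedge(1-J)\le C(b)e^{k_i-k}.\tag{4.5}$$

Suppose a promising trial is unspoiled at time $\ell L$. On the smaller half-disks, the conditional laws of the field at the end of the trial and at time $\ell L$ are uniformly equivalent. Indeed, their boundary data agree, and their means differ by a bounded amount by Koebe's theorem and reflection. So the trial succeeds with probability at least $q'>0$ given $\mathcal F_{\ell L}$.

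The square and second tube of trial $i$ lie at distance comparable to $re^{k_i}$ from $0$. For large $L$, Lemma 2.2(i) therefore gives
$$\mathbf E[2^{-Z_\ell}\mid\mathcal F_{\ell L}]\le(1-q'/2)^{U/4},\tag{4.6}$$
where $U$ counts the promising, unspoiled trials.

We bound $U$ under $\mathbf Q$. By (4.3), choose $b$ so that, given $\mathcal F_{iL}$, a trial is made or the cemetery is reached with probability at least $\frac12$. For large $\varrho$, a promising trial ends with $J\in[\frac13,\frac23]$ at a time at least $k_i+\log(b\varrho)-C$. Summing (4.3) and using (4.5), choose $\varrho$ so that it is then spoiled with probability at most $\frac12$. The change of weight during a promising trial is bounded below.

So, given $\mathcal F_{iL}$, with probability at least $q_1$ either trial $i$ is promising and unspoiled at time $(i+1)L$, or the cemetery has been reached. Here $q_1>0$ depends on neither $L$ nor $\delta$. Outside an event of probability $Ce^{-c\ell}$, this happens for at least $q_1\ell/2$ indices.

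Let $\Delta_i$ be the number of earlier trials spoiled during $[iL,(i+1)L]$. By (4.3) and (4.5),
$$\mathbf Q[\Delta_i\ge j\mid\mathcal F_{(i-1)L}]\le CLe^{-cjL},\qquad j\ge1.$$
Take $L$ large and apply Chernoff's bound to even and odd $i$ separately. This gives $\mathbf Q[\sum\Delta_i>q_1\ell/4]\le Ce^{-c\ell}$. Undoing the weighting,
$$\mathbf E[J_{\ell L}^\beta;\ U<q_1\ell/4]\le Ce^{-(\nu L+c)\ell}.$$
By (4.2), this bounds the contribution of $\{U<q_1\ell/4\}$. On the complement use (4.6) and $\mathbf P[\text{alive at }\ell L]\le Ce^{-\nu L\ell}$. ∎

*Proof of Proposition 4.3.* Choose $\delta$ so small that $\nu L+c>L$. Let $r$ be a small constant times $se^{-\ell L}$. If $\eta$ dies by time $\ell L+1$, then $\mathbf K$ has diameter less than $s/2$, and Lemma 4.4 excludes arms from $[r,2r]$.

Otherwise, by Lemma 4.7, arms require $S$ to occur in the square of every successful trial. These squares are disjoint. By Lemma 3.3, this has conditional probability at most $2^{-Z_\ell}$ given $H$. Sum over the $O(e^{\ell L})$ intervals, apply Lemma 4.8, and let $\ell\to\infty$. ∎

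### 4.4 Proof of the barrier estimate

*Proof of Proposition 4.1.* Take $p$ from Lemma 4.2. Let $m(\epsilon)$ be the least $m\in2\pi\mathbf N_0$ such that, at mesh $\epsilon$, the variable $N_n(B)$ exceeds $m$ with probability at most $p$ for every unit disk $B$. This function is bounded on compact subsets of $(0,1]$.

If it is bounded on $(0,1]$, then Lemma 4.2 applies with $m_n=0$ by scaling. Finitely many applications of Proposition 4.3 then give $\mathsf P(a_0)$ for any $a_0>0$.

Suppose it is unbounded. Choose $\epsilon_n$ such that $m_n:=m(\epsilon_n)=\max_{[\epsilon_n,1]}m\to\infty$. Smaller disks correspond to coarser meshes, so Lemma 4.2 applies again. Proposition 4.3 now gives $\mathsf P(a)$ for *every real* $a$.

By the minimality of $m_n$, with positive probability there are infinitely many taut strands $\sigma_n$, in a fixed disk and of diameter at least $1/10$, with $w(\sigma_n)\ge m_n-C$. Here $C$ is random and finite. Lift them so that their chords have direction in $[0,2\pi)$. Their angles are then at most $C'-m_n$.

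Apply Lemma 2.5(ii) with a small $s$. Passing between a core and the outside of its trap requires crossing a side of the trap. So the $\sigma_n$ cross a flow line with angle in $\frac\pi2\mathbf Z$. We can take this crossing when $\sigma_n$ first leaves a trap in which it starts, or first leaves a thin neighborhood of the simply connected set in the proof of that lemma. There are finitely many such regions, and a taut arc does not wind around its starting point. By Hopf's theorem, the lift at the crossing is bounded in $n$.

Reverse $\sigma_n$ if necessary and change its lift by a bounded amount. This produces a compatible right-to-left crossing with angles at most $C''-m_n$, which contradicts $\mathsf P(a)$ for some real $a$. ∎

## 5 Convergence

From now on $m_n=0$. A **$\theta$-strand** is a strand of either type whose angle is $\theta$ modulo $2\pi$.

### 5.1 Branches

**Lemma 5.1.** *Let $\theta\in\frac\pi2\mathbf Z$. Almost surely, sequences of $\theta$-strands cross no $\theta$-line and no $(\theta+\pi)$-line, and they cross no $(\theta+\pi/2)$-line from right to left.*

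*Proof.* Take $\theta=0$. Proposition 4.1 excludes compatible right-to-left crossings when the angle of the line exceeds that of the strands. Equal angles are also excluded. Indeed, by (2.1), the event that a line traverses a given rectangle with a given lift is continuous in its angle, and countably many rectangles suffice. By reflection, compatible left-to-right crossings are excluded when the angle of the line is at most that of the strands.

Suppose $0$-strands cross a line of angle $\phi\in\{0,\pi/2\}$ from right to left. Lift them compatibly. Their angles are multiples of $2\pi$, and they must exceed $\phi$. Their reversals then cross compatibly from left to right with angles at least $\pi>\phi$, a contradiction. Reflection handles left-to-right crossings of $0$-lines, and reversal handles $\pi$-lines. ∎

**Lemma 5.2.** *Almost surely, the following holds for every sequence of $\theta$-strands which lie in a bounded set and start in a compact subset of the interior of a $\theta$-trap. Along a subsequence, their parts after leaving any neighborhood of the trap converge uniformly, modulo parameterization, to an arc of the trunk.*

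*Proof.* Take a thin Jordan neighborhood of the trap and a long piece of its trunk, in which the three lines are crosscuts. By Lemma 5.1, the strands stay within $o(1)$ of the correct side of each crosscut. They therefore stay within $o(1)$ of the trap and the trunk.

To advance along the trunk, they must pass through the interiors of the small traps of Lemma 2.5(i). After entering one of these, they cannot return to an earlier part of the trunk, by the same argument. These traps are dense along the trunk, so the convergence is uniform. ∎

*Proof of Theorem 1.2.* By translation we may take $z$ rational. It lies inside arbitrarily small traps whose trunks are on its flow line. The branch leaves every bounded set, so Lemma 5.2 applies. Every subsequence thus has a further subsequence with the asserted limit. ∎

### 5.2 Coalescence

Two branches with a common limit might still run side by side without meeting. The Peano curve would then have long thin excursions. We rule this out in two steps.

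**Lemma 5.3.** *There is $r_0<\infty$ such that almost surely any two sequences of forward $0$-strands which converge to the same nontrivial arc come within distance $r_0\epsilon_n$ of each other for large $n$.*

*Proof.* Say that $B(z,10s)$ **fails** if it contains two forward $0$-strands of diameter at least $s$ which are within $\vartheta s$ of each other modulo parameterization, but whose ranges are more than $r_0\epsilon$ apart. Let $q(\epsilon)$ be the supremum over $z$ of its probability for $s=1$.

An arc of diameter $1/10$ passes a chain of at least $c/s$ grid disks of radius $10s$ with disjoint doubles. There are at most $Cs^{-2}C^m$ such chains of length $m$ in a bounded set. By Lemmas 2.2(ii) and 3.3, there is $p>0$ such that
$$q(\epsilon_n/s)\le p\text{ for all }n\quad\Longrightarrow\quad\limsup_n\mathbf P[\text{some chain has only failing disks}]\le Ce^{-c/s}.\tag{5.1}$$
This holds even if $r_0$ depends on $n$. Fix $s_0$ for which the bound is less than $p/3$.

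By Lemmas 2.5(ii) and 5.1, every strand of diameter $1/4$ in $B(0,10)$ eventually meets one of finitely many cores of small traps. Choose $\vartheta$ so that, with probability at least $1-p/3$, the $2\vartheta$-neighborhood of each core lies inside its trap.

On this event, suppose $B(0,10)$ fails. Split the first strand into three parts of diameter at least $1/4$. Along the middle part, both strands enter the same trap. If it is a $0$-trap, their futures converge to a common arc by Lemma 5.2. If it is a $\pi$-trap, their reversed pasts do. In either case, for large $n$ there is a chain of failing disks at scale $s_0$.

By (5.1) and a subsequence argument, there is $\epsilon_0$, independent of $r_0$, such that $q(\epsilon/s_0)\le p$ implies $q(\epsilon)\le p$ for $\epsilon<\epsilon_0$. Take $r_0>\vartheta/\epsilon_0$. Then $q=0$ on $[\epsilon_0,\infty)$, so $q\le p$ everywhere.

Two sequences violating the lemma would give failing chains at every small scale. By (5.1), after rescaling, this has probability $0$. ∎

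**Lemma 5.4.** *Almost surely, two sequences of forward $0$-strands which converge to the same nontrivial arc of a $0$-line share a vertex for large $n$.*

*Proof.* Fix an integer $M\ge2r_0+3$. Among $M+1$ forward $0$-strands with a common limit, two must meet. Otherwise they would traverse a thin rectangle in order, and by Lemma 5.3 the outermost two would be joined by a lattice path with at most $M$ vertices. That path would have to meet all $M+1$ strands.

Draw $2M+1$ parallel arcs which start outside a square $D$, enter it from the west, merge inside it, and leave to the east. By Lemma 2.1, the $0$-lines follow them with positive probability. On this event, Theorem 1.2 and the previous paragraph show that the branches along two consecutive odd-numbered arcs merge in $D$.

Let $A_i$ be the limit of the events that two forward $0$-strands, entering $D$ near arcs $2i-1$ and $2i+1$, merge in $D$. For some $i$, with probability bounded below independently of $D$, arc $2i$ is followed and $\mathbf P[A_i\mid H]\ge1/M$. By Lemma 3.3, the last condition depends only on the field in a slightly larger square.

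By Lemma 2.4, in each time interval a $0$-line follows arc $2i$ through infinitely many disjoint squares in which $\mathbf P[A_i\mid H]\ge1/M$. By conditional independence, $A_i$ occurs in one of them. Any strand converging to the line enters that square between the two merging strands, so it merges with them. ∎

### 5.3 The Peano curve

*Proof of Theorem 1.1.* The branches of $\mathcal T_0$ from two fixed vertices have the same scaling limit, by Lemma 5.2. By Lemma 5.4 they merge with probability tending to $1$ as $\epsilon\to0$, hence almost surely. So $\mathcal T_0$ is connected, and by symmetry so is $\mathcal T_2$. Both are infinite. By Lemma 3.1(i), their interface is a single bi-infinite path. Orient it with $\mathcal T_0$ on its right. This is a fair coin, since adding $2$ to $\mathsf h$ exchanges the trees.

Between its visits to two vertices, the path fills the region enclosed by their branches in $\mathcal T_0$ and $\mathcal T_2$, stopped where they merge. Take vertices converging to distinct rational points $z,z'$. By Theorem 1.2 and Lemma 5.4, the four stopped branches converge uniformly to the boundary of the Jordan domain filled by space-filling $\mathrm{SLE}_{16/\kappa}$ between $z$ and $z'$. The order of the visits therefore converges. The boundary has zero area, so the time between the visits converges as well.

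Fix a compact time interval and $s>0$. By continuity, there are finitely many rational points, including $0$, whose hitting times cut a neighborhood of the interval into pieces on which the SLE curve has diameter less than $s$. For large $n$, the discrete path has nearly the same hitting times. Between them it stays within $o(1)$ of the corresponding pieces. Its uniform distance from the SLE curve on the interval is thus at most $2s+o(1)$. Since $16/\kappa=8+4\sqrt3$, this proves the theorem. ∎
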